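# STRAIGHTENING HEDGEHOGS

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We determine the topology of the hedgehogs of an arbitrary holomorphic germ with an irrationally indifferent fixed point, provided the denominators of its rotation number satisfy $\log q_{n+1}\le q_n^A$ for some $A$ and all large $n$. This class contains all Brjuno numbers and uncountably many others. Every such hedgehog is homeomorphic to a star-shaped set whose rays are permuted as by the rotation. It is the Lelek fan in the non-linearisable case, and a Jordan disk with hairs in the linearisable case. In particular, a Siegel disk with Brjuno rotation number, compactly contained in a simply connected domain of univalence, is a Jordan domain.*

## 1. Introduction.

Let $f(z)=e^{2\pi i\alpha}z+O(z^2)$ be a holomorphic germ with $\alpha$ irrational, and let $p_n/q_n$ be the convergents of $\alpha$. The germ is *linearisable* if it is holomorphically conjugate to a rotation near $0$, and its *Siegel disk* is then the largest domain of linearisation. By the work of Siegel, Brjuno and Yoccoz (see [16]), all germs with rotation number $\alpha$ are linearisable exactly when $\sum q_n^{-1}\log q_{n+1}<\infty$, that is, when $\alpha$ is a *Brjuno number*. Invariant sets exist whatever the arithmetic:

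**Theorem (Pérez-Marco, [10]).** *If $f$ and $f^{-1}$ are univalent near the closure of a Jordan domain containing $0$, then this closure contains a full continuum $K$ which contains $0$, meets the boundary of the domain, and satisfies $f(K)=K$.*

A *Siegel compactum* is a full continuum $K\supsetneq\{0\}$ such that $f$ is univalent near $K$ and $f(K)=K$. It is a *hedgehog* if it does not lie in the closure of a linearisation domain.

The topology of these sets is understood for special maps. For quadratic polynomials and Inou–Shishikura maps with rotation number of high type, Cheraghi [5] proved that the postcritical set is a Jordan curve, a hairy Jordan curve or a Cantor bouquet. Shishikura and Yang [14] proved that the quadratic Siegel disks of high type are Jordan domains. Lim [9] has announced the extension to all quadratic polynomials with an irrationally indifferent fixed point. These results rest on renormalisation theories for maps with a critical point.

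For general germs, Pérez-Marco has established recurrence, empty interior and unique ergodicity of non-linearisable hedgehogs (see [11], [12]). Their finer topology has been explored through examples. Biswas constructed a hedgehog containing smooth *combs*, that is, copies of a Cantor set times an interval [1], and one whose fixed point is inaccessible [2]. Chéritat [6] constructed a univalent map with a relatively compact Siegel disk bounded by a pseudo-circle. To our knowledge, no non-Brjuno number was known for which every hedgehog contains even one arc.

We show that a mild arithmetic condition determines the topology for all germs. The condition is

$$\log q_{n+1}\le q_n^{A}\quad\text{for some } A\ge1 \text{ and all large } n. \tag{T}$$

It holds for all Brjuno numbers. It also holds for uncountably many non-Brjuno numbers, for instance whenever $q_n\le\log q_{n+1}\le q_n^2$ for large $n$.

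A *fan* is an arcwise connected, hereditarily unicoherent continuum with exactly one branch point. It is *smooth* if the arc from the branch point to $z$ varies continuously with $z$. All smooth fans with dense end points are homeomorphic ([3], [4]). This continuum is the *Lelek fan*, or Cantor bouquet.

**Main Theorem.** *Let $f$ be any germ whose rotation number satisfies (T), let $K$ be any Siegel compactum of $f$, and let $\Omega$ be the interior of $K$. There is a homeomorphism $\Xi$, fixing $0$, from $K$ onto a star-shaped set*

$$S=\{re^{2\pi i\theta}:\ \theta\in\mathbf R/\mathbf Z,\ 0\le r\le \ell(\theta)\}.$$

*Call the preimages of the radial segments of $S$ the hairs of $K$. Then:*

*(a) $f$ maps the hair of angle $\theta$ onto the hair of angle $\theta+\alpha$.*

*(b) If $f$ is non-linearisable, then $K$ is a Lelek fan.*

*(c) If $f$ is linearisable, then $\Omega$ is a linearisation domain, and $\partial\Omega$ is a Jordan curve meeting each hair exactly once.*

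*(d) Every non-empty relatively open subset of $K\setminus\overline\Omega$ contains end points of hairs, and contains a comb.*

Thus all these compacta are arcwise connected and contractible, and the non-linearisable ones are all homeomorphic.

**Corollary.** *Let $f$ be univalent on a simply connected domain which compactly contains its Siegel disk. If the rotation number satisfies (T), in particular if it is a Brjuno number, then the Siegel disk is a Jordan domain.*

Chéritat's examples show that neither statement holds without an arithmetic hypothesis. We first construct a sequence of coordinates around $K$ and compare them with one another. The theorem is deduced in section 3.

## 2. The construction.

### 2.1 General idea of the construction.

For each large $n$ we build a coordinate $\Phi_n$ on a thin neighbourhood of $K$, in which the first $q_{n+1}$ iterates of $f$ are almost translations. The hairs will be limits of vertical half-lines in these coordinates.

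Seen at level $n$, a vertical line of level $n+1$ is nearly a trajectory of a periodic holomorphic vector field. Such a trajectory may fold or spiral. We prove that a field of "degree" $d$ can do so only on the scale $\log^2d$. A field of large degree is extremely small on $K$, and this forces a doubly exponential drop in the size of the return maps. Condition (T) allows only finitely many such drops.

The use of the external circle map, of quasi-invariant curves and of the maximum principle is due to Pérez-Marco ([10], [11]). The real estimates, the gluing in Lemma 2.5.1 and the form of inequality (10) come from Yoccoz ([15], [16], [17]). The formula of Proposition 2.6.2 resembles the models of Buff–Chéritat and Cheraghi (see [5]). The ordering of points along a hair resembles the head-start argument of [13].

Constants $C,c$, and those implicit in $O(\cdot)$ and $\lesssim$, may depend on $f$ and $K$, but not on the levels or the points considered. Levels are always large, and $o(1)$ tends to $0$ uniformly as $n\to\infty$. For Koebe's theorems and harmonic measure we refer to [8].

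### 2.2 The external circle map.

Let $E(\zeta)=e^{2\pi i\zeta}$ and $\tilde K=E^{-1}(K)$, and let $F$ be a lift of $f$. Bounded $1$-periodic holomorphic functions of $\zeta$ are regarded as functions of $z=E(\zeta)$, with $i\infty$ corresponding to $z=0$.

Let $\psi$ map the lower half-plane conformally onto $\mathbf C\setminus\tilde K$ and commute with translation by $1$. By [10, Theorem 2], $g=\psi^{-1}F\psi$ extends across $\mathbf R$ as the lift of an analytic circle diffeomorphism with rotation number $\alpha$ modulo $1$. We take $\alpha$ to be the translation number of $g$.

Put $\beta_n=|q_n\alpha-p_n|$ and $\alpha_n=\beta_{n+1}/\beta_n$, so that $q_{n+1}<1/\beta_n<2q_{n+1}$. Let

$$G_n=(F^{q_n}-p_n)^{(-1)^n},\qquad g_n=(g^{q_n}-p_n)^{(-1)^n},\qquad m_n=g_n-\mathrm{id},\qquad M_n=\max_{\mathbf R} m_n .$$

The map $g_n$ has translation number $\beta_n$. By Denjoy's theorem, $0<m_{n+1}<m_n$ and $\beta_n\le M_n\to0$.

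Let $\mathcal H_n$ be the set of maps $H=F^j+k$ with $|j|\le q_{n+1}$ and $k\in\mathbf Z$, and put $s(H)=j\alpha+k$. It contains $G_n$ and $G_{n+1}$. The numbers $s(H)$ leave no gap of length $2\beta_n$ in $\mathbf R$.

We use Yoccoz's estimates ([15], [17]; see also [11]), applied to $g$ and $g^{-1}$. For real $x$ and $|j|\le q_{n+1}$,

$$\sum_{|i|<q_{n+1}}m_n(g^ix)\le2,\qquad |m_n'|\lesssim M_n^{1/2},\qquad |D\log Dg^j(x)|\lesssim \frac{M_n^{1/2}}{m_n(x)} .\tag{1}$$

Since $g^j$ maps $[x,g_nx]$ onto $[g^jx,g_ng^jx]$, it follows that

$$Dg^j(x)=\frac{m_n(g^jx)}{m_n(x)}\,\bigl(1+O(M_n^{1/2})\bigr).\tag{2}$$

**Lemma 2.2.1.** *We have $M_{n+2}\le\frac23M_n$. For $k\le n$, we have $\beta_n/\beta_k\le2M_n/M_k$ and $m_n/m_k\lesssim M_n/M_k$.*

**Proof:** Since $\beta_n>2\beta_{n+2}$, we have $g_n>g_{n+2}^2$. By (1), this gives $m_n\ge\frac32m_{n+2}$.

Let $m_k(x_0)=M_k$. The interval $[x_0,g_kx_0]$ is covered by $\lceil\beta_k/\beta_n\rceil$ intervals of the form $[x,g_nx]$, which gives the second inequality.

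Any $x$ is sent by some $g^j$ with $|j|\le q_{k+1}$ into $[x_0,g_k^2x_0]+\mathbf Z$, where $m_k\ge M_k/2$. This map has bounded distortion on $[x,g_kx]\supset[x,g_nx]$, so it changes $m_n/m_k$ by a bounded factor. ◇

**Lemma 2.2.2.** *For $x\in\mathbf R$ and $|j|\le q_{n+1}$, the map $g^j$ is defined on the disk of centre $x$ and radius $M_n^{-1/4}m_n(x)$. On this disk $(g^j)'=Dg^j(x)(1+O(M_n^{1/4}))$.*

**Proof:** We treat $j>0$ by induction. Suppose that for $i<j$ the derivative of $g^i$ on the disk differs from $Dg^i(x)$ by a relative error at most $1/2$. By (2), the images of the disk lie within $O(M_n^{3/4})$ of $\mathbf R$, so $g^j$ is defined.

The chain rule for the Schwarzian derivative, with (1) and (2), gives $Sg^j=O(M_n/m_n(x)^2)$ on the disk. The function $u=(g^j)''/(g^j)'$ satisfies $u'=Sg^j+u^2/2$ and $u(x)=O(M_n^{1/2}/m_n(x))$. Integrating along radii, $u$ remains $O(M_n^{1/2}/m_n(x))$ on the disk. A second integration gives the claim, with a constant independent of $j$. ◇

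### 2.3 Almost linearising coordinates.

Put $\rho_n=M_n^{-1/8}$ and $R_n=M_n^{-1/10}$, so that $R_n=o(\rho_n)$. At level $n$ write $\sigma_r(x)=x-irm_n(x)$, and let

$$\mathcal N_n(r)=\tilde K\cup\{\psi(\sigma_{r'}(x)):\ x\in\mathbf R,\ 0<r'<r\}.$$

Its projection, together with $0$, is a Jordan domain containing $K$. For $r\le\rho_n$ these domains shrink to $K$ as $n\to\infty$.

**Proposition 2.3.1.** *There are a constant $r_1$ and univalent maps $\Phi_n:\mathcal N_n(\rho_n)\to\mathbf C$ with the following properties.*

*(a) $\Phi_n(\zeta+1)=\Phi_n(\zeta)+1/\beta_n$, and $\Phi_n(\zeta)-\zeta/\beta_n$ has a purely imaginary limit at $i\infty$.*

*(b) $\operatorname{Im}\Phi_n>0$ on $\tilde K$. For $r_1\le r\le\rho_n$,*

$$\{\operatorname{Im}w>-r/2\}\subset\Phi_n(\mathcal N_n(r))\subset\{\operatorname{Im}w>-2r\}.$$

*For $r_1/2\le r<\rho_n$ we have $|m_n(x)\,(\Phi_n\psi)'(\sigma_r(x))-1|\le1/100$.*

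*(c) For $H\in\mathcal H_n$, the map $H^{(n)}=\Phi_nH\Phi_n^{-1}$ is defined and univalent on $\{\operatorname{Im}w>-\rho_n/4\}$. With $\tau=\operatorname{Im}w+\rho_n$,*

$$H^{(n)}(w)=w+\frac{s(H)}{\beta_n}+O(\tau^{-1}),\qquad (H^{(n)})'(w)=1+O(\tau^{-2}),\qquad G_n^{(n)}(w)=w+1+O(\tau^{-2}).$$

We need the following lemma.

**Lemma 2.3.2.** *Let $h$ be univalent on $D(w,r)$, with $r$ large. Suppose that on $D(w,r/2)$ we have $h(u+1+e_1(u))=h(u)+1+e_2(u)$, where $e_1,e_2=O(r^{-2})$. Then $h'(w)=1+O(r^{-2})$.*

**Proof:** Koebe's theorem gives $h'=1+O(1/r)$ on $D(w,r/2)$. By Cauchy's estimate, $h''=O(r^{-2})$ on $D(w,r/4)$. Now apply Taylor's formula at $w$. ◇

**Proof of Proposition 2.3.1:** We drop the index $n$ from $\rho,m,\beta,\mathcal N,\Phi$. By (2) and Lemma 2.2.2, for $r\le2\rho$ and $|j|\le q_{n+1}$,

$$g^j(\sigma_r(x))=\sigma_r(g^jx)+O\bigl(r\rho^{-2}m(g^jx)\bigr).\tag{3}$$

So every $H\in\mathcal H_n$ is univalent near the closure of $\mathcal N(\rho)$, and maps $\mathcal N(r)$ into $\mathcal N(r+1)$.

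Let $V=G_n-\mathrm{id}$, and let $z=\sigma_r(x)$ with $r$ large and $r\le\rho$. Koebe's theorem for $\psi$ on $D(z,rm(x))$ gives

$$V(\psi z)=\psi'(z)\,m(x)\,(1+O(1/r)),\qquad V'(\psi z)=O(1/r).\tag{4}$$

By the maximum principle, $V'=O(1/\rho)$ on $\mathcal N(\rho)$.

By (1) and (4), $V$ is nearly tangent to the boundary curve $\psi\sigma_\rho$. This curve is simple and periodic, so its tangent has total turning zero over a period. Hence $V$ has no zero in $\mathcal N(\rho)\cup\{i\infty\}$.

Integrating $d\zeta/V$ over a period of the curve gives $|V(i\infty)|\le2M_n$. Since $F-\mathrm{id}$ tends to $\alpha$ plus an integer, this integer is $0$, and $V(i\infty)=\beta$. Define

$$W=\int\frac{d\zeta}{V},\qquad \Phi=W+\tfrac12\log V .$$

Both gain $1/\beta$ when $\zeta$ gains $1$, and $\Phi'=(1+V'/2)/V$. By (4),

$$(\Phi\psi)'(\sigma_r(x))=\frac{1+O(1/r)}{m(x)},\tag{5}$$

and the same holds for $W$. Fix $r_0$ so that this error is at most $1/100$ for $r\ge r_0/2$.

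For $r_0\le r\le\rho$, the curve $\Phi\psi\sigma_r$ is a graph of slope at most $1/10$. The argument principle, applied to $e^{2\pi i\beta\Phi}$, shows that $\Phi$ maps $\mathcal N(r)$ conformally onto the region above this graph. Likewise $W$ is univalent. Let $\delta(w)$ be the distance from $w$ to the boundary of $\Phi(\mathcal N(\rho))$. It is comparable to the corresponding distance in the coordinate $W$.

Let $\chi=W^{-1}$, so that $\chi'=V\circ\chi$ and $G_n(\chi(v))=\chi(v)+\chi'(v)$. Where $\delta$ is large, Koebe's theorem gives $\chi''/\chi'=O(\delta^{-1})$ and $\chi'''/\chi'=O(\delta^{-2})$. Hence $G_n(\chi(v))=\chi(v^*)$, with

$$v^*=v+1-\frac{\chi''(v)}{2\chi'(v)}+O(\delta^{-2}).$$

Since $\Phi\chi(v)=v+\frac12\log\chi'(v)$, the first order terms cancel, and

$$G_n^{(n)}(w)=w+1+O(\delta(w)^{-2}).\tag{6}$$

Now let $h=H^{(n)}$ and $w\in\Phi(\mathcal N(\rho/2))$. For $u\in D(w,\delta(w)/2)$, (3) and (5) show that $\delta(u)\gtrsim\rho$ and $\delta(h(u))\gtrsim\rho$. As $h$ commutes with $G_n^{(n)}$, (6) and Koebe's theorem show that $|h'(u)|$ is comparable to $1$. The one-quarter theorem then gives $\delta(h(u))\gtrsim\delta(w)$.

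Lemma 2.3.2 therefore applies, and $h'(w)=1+O(\delta^{-2})$. Also $h(w)-w\to s(H)/\beta$ at $i\infty$. Integrating along the vertical half-line above $w$, we get

$$h(w)=w+s(H)/\beta+O(\delta^{-1}).\tag{7}$$

By (3) and (5), every point of the curve $\Phi\psi\sigma_{r_0}$ is within $O(1)$ of an image of $\Phi\psi\sigma_{r_0}(0)$ under some $H^{(n)}$. So by (7) the height of this curve has oscillation $O(1)$. Choose the constant of integration so that its minimal height is $0$ and (a) holds.

Then (b) follows from (5) by integrating in $r$. Finally, $\delta(w)\gtrsim\tau$ on $\{\operatorname{Im}w>-\rho/4\}$, which gives (c). ◇

For $k\le n$ put $\Psi_{k,n}=\Phi_k\Phi_n^{-1}$.

**Lemma 2.3.3.** *The map $\Psi_{k,n}$ is defined and univalent on $\{\operatorname{Im}w>-R_n\}$, and takes values in $\{\operatorname{Im}>-CR_k\}$. It maps the closed upper half-plane into $\{\operatorname{Im}\ge-C\}$. For $\operatorname{Im}w\ge-R_n/2$,*

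$$|\Psi_{k,n}'(w)|\lesssim\frac{\beta_n}{\beta_k}+\frac1{\operatorname{Im}w+R_n}.\tag{8}$$

**Proof:** Lemma 2.2.1 gives $R_nm_n\lesssim R_km_k$, so $\mathcal N_n(2R_n)\subset\mathcal N_k(CR_k)$. Also $\mathcal N_n(r_1)\subset\mathcal N_k(r_1)$. The first assertions now follow from Proposition 2.3.1(b).

The point $w^+=G_k^{(n)}(w)$ equals $w+\beta_k/\beta_n+o(1)$, and $|\Psi_{k,n}(w^+)-\Psi_{k,n}(w)|\le2$. The disk about $w$ of radius $\min\{\operatorname{Im}w+R_n,\ \beta_k/2\beta_n\}$ does not contain $w^+$, so its image omits $\Psi_{k,n}(w^+)$. The one-quarter theorem gives (8). ◇

### 2.4 Trajectories of periodic vector fields.

This section is independent of the dynamics. Let $X$ be holomorphic, bounded and $1$-periodic on $\{\operatorname{Im}\zeta>-3\}$, with $X(i\infty)>0$. Put $\mu_X(y)=\sup_{\operatorname{Im}\zeta\ge y}|X|$. We assume that, for some $d\ge3$,

$$\mu_X(y)\le e^d\mu_X(y+1)\qquad(y\ge-2).\tag{9}$$

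Then $X$ has $O(d)$ zeros modulo $1$ in $\{\operatorname{Im}\zeta\ge0\}$. Moreover, $\arg X$ has variation $O(d)$ on any vertical segment there which is free of zeros.

To see this, apply Jensen's formula in $|z|<e^{4\pi}$, centred at a point of $|z|=1$ where $|X|$ is maximal. It shows that there are $O(d)$ zeros in $|z|\le e^{2\pi}$. Dividing by the corresponding Blaschke product of that disk leaves a function whose logarithmic derivative is $O(d)$ on $|z|\le1$, by Harnack's inequality. Each Blaschke factor contributes at most $2\pi$ to the variation.

We use Beurling's estimate in the following form. If a point is within distance $1$ of an unbounded closed connected set, Brownian motion from that point hits the set before moving a distance $2$, with probability at least $c$. By iteration, the probability of moving a distance $l$ through such points without hitting the sets is $O(e^{-cl})$.

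Throughout, $L$ denotes an integer which is a sufficiently large constant multiple of $\log d$, up to rounding.

**Lemma 2.4.1.** *Suppose $|X|\le B$ on a curve $\gamma$ joining $i\infty$ to a point of height $y\ge0$. Then $\mu_X(y)\le Be^{Cd}$ and $\mu_X(y+L)\le2B$.*

**Proof:** We may assume $B\le\mu_X(y)$. Every point of height at least $y$ is within distance $1$ of $\gamma+\mathbf Z$. Seen from such a point, $\gamma+\mathbf Z$ has harmonic measure at least $c$ in $\{\operatorname{Im}>y-1\}$. The two-constants theorem and (9) give

$$\log\mu_X(y)\le c\log B+(1-c)(\log\mu_X(y)+d),$$

which is the first claim. The same theorem in $\{\operatorname{Im}>y\}$ then gives $\log\mu_X(y+L)\le\log B+O(de^{-cL})$. ◇

The main estimate of the paper is the following.

**Proposition 2.4.2.** *Let $\gamma:(0,\infty)\to\{\operatorname{Im}\ge0\}$ solve $\gamma'=iX(\gamma)$, with $\operatorname{Im}\gamma(t)\to\infty$ as $t\to\infty$. Suppose that, for some $\kappa,T>0$, we have $|X(\gamma(t))|\le\kappa/\min(t,T)$ for all $t$, and that $\operatorname{Re}\gamma$ has oscillation at most $\kappa$ on $[T,\infty)$. Then $\operatorname{Re}\gamma$ has oscillation $O(\log^2d)$ on $(0,\infty)$, with a constant depending only on $\kappa$.*

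**Proof:** Since $X(i\infty)>0$, the trajectory has a vertical asymptote. It is simple and disjoint from its integer translates. By the symmetry $\zeta\mapsto-\bar\zeta$, it suffices to bound its displacement to the right of the asymptote.

Reverse time, so that $\gamma$ is defined on $(-\infty,0)$, comes down from $i\infty$, and solves $\gamma'=-iX(\gamma)$. After a real translation, the asymptote lies in $\{-1<\operatorname{Re}<0\}$, and the lines $\operatorname{Re}\zeta\in\mathbf Z$ are transverse to $\gamma$ and contain no zero of $X$.

Suppose $\gamma$ reaches the line $\operatorname{Re}\zeta=N$, where $N>10L$ is an integer. For $1\le k\le N$, let $t_k$ be the first time at which $\operatorname{Re}\gamma=k$, and put $\gamma_k=\gamma(-\infty,t_k]$. Let $J_k\subset\{\operatorname{Re}<k\}$ be the domain bounded by $\gamma_k$ and the vertical half-line above $\gamma(t_k)$. We discard the part of $\gamma$ after $t_N$.

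**Step 1. There are no long folds.** *For $L\le k\le N$, no point $\gamma(t)+m$ with $t>t_k$ and $m\in\mathbf Z_{\ge0}$ lies in $J_k\cap\{\operatorname{Re}\le k-L\}$.*

Since $L>\kappa+2$, we have $|t_k|<T$. So $|X|\le B:=\kappa/|t_k|$ on $\gamma_k$. By Lemma 2.4.1, $|X|\le Be^{Cd}$ on $\overline{J_k}$.

Every point of $J_k$ is within distance $1$ of $\gamma_k+\mathbf Z$. The two-constants theorem in $J_k\setminus(\gamma_k+\mathbf Z)$ therefore gives $|X|\le2B$ on $J_k\cap\{\operatorname{Re}\le k-L/2\}$. The part of $\gamma+m$ after time $t_k$ thus has length at most $2\kappa$ in this set.

This part ends outside $J_k$, and can leave $J_k$ only through the line $\operatorname{Re}\zeta=k$. If it visited $J_k\cap\{\operatorname{Re}\le k-L\}$, the length just bounded would be at least $L/2$. This is impossible for $L>4\kappa$.

**Step 2. The channel.** Let $I$ be the vertical segment going up from $\gamma(t_N)$ to the next point of $\gamma_N+\mathbf Z$. Such a point exists, because $\gamma_N+1$ starts in $J_N$ and ends outside it. The segment $I$ and an arc of $\gamma$ project to a simple closed curve in $\mathbf C/\mathbf Z$. Hence the upper end of $I$ lies on $\gamma_N+1$.

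Let $D$ be the Jordan domain bounded by $\gamma_N$, by $I$, and by the initial part of $\gamma_N+1$. It is disjoint from $\gamma_N+\mathbf Z$ and from its own integer translates.

For $2\le k<N$, let $D_k'$ be the component of $D\cap\{\operatorname{Re}<k\}$ containing the upper end of $D$. One of the vertical crosscuts of $D$ which bound $D_k'$ separates it from $I$. Call this crosscut $I_k$, and let $D_k$ be the component of $D\setminus I_k$ containing $D_k'$. The sets $D_k$ increase with $k$.

The ends of $I_k$ are points $\gamma(t)$ and $\gamma(t')+1$ with $t,t'\ge t_{k-1}$. If $k+L\le N$, then $D_k'\subset J_{k+L}$, so Step 1 gives $t,t'\le t_{k+L}$. Consequently

$$D_k\subset\{\operatorname{Re}\le k+L+1\}\qquad(k+L\le N).$$

For $k<N$ let $\nu_k$ be the number of zeros of $X$ in $D_k$. For $k\ge N$ put $\nu_k=Cd$, an upper bound for the number of zeros in $D$. Put $S_k=1+\nu_2+\dots+\nu_k$.

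**Step 3. Counting zeros.** *For $4L\le j\le N-L$,*

$$S_{j-3L}\lesssim\sum_{l\ge0}e^{-cl}\nu_{j+l}.\tag{$*$}$$

Let $\tilde W$ be the union of the integer translates of $D\cup\gamma(-\infty,t_j)$. Then $W=E(\tilde W)\cup\{0\}$ is a Jordan domain with a slit, bounded by the projection of $\gamma[t_j,t_N]\cup I$.

Let $h:\mathbf D\to W$ be the Riemann map with $h(0)=0$ which sends $1$ to the tip of the slit. Let $I'\subset\partial\mathbf D$ be the arc corresponding to $I$, and let $b=e^{i\vartheta}$, $0<\vartheta<2\pi$, be its midpoint. In the disk our differential equation becomes $u'=2\pi uP(u)$, where

$$P(u)=\frac{X(h(u))\,h(u)}{u\,h'(u)},\qquad P(0)>0 .$$

The zeros $a_i$ of $P$ correspond to the zeros of $X$ in $D$.

*Position of the zeros.* For $k>j$, the segment $I_k$ projects to a crosscut of $W$ separating $0$ from the projection of $D\setminus \overline{D_k}$. Let $i\ge j+4$. A point of $I_i$ is within distance $1$ of $\partial D$, and all points of $\partial D$ within distance $2$ of it belong to $\partial\tilde W$. So Brownian motion from $I_i$ is stopped on $\partial \tilde W$ before reaching $I_{i+2}$, with probability at least $c$.

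Hence $I_k$ is reached from $0$ with probability $O(e^{-c(k-j)})$. By Beurling's projection theorem, the part of $\mathbf D$ cut off by $I_k$ has diameter $O(e^{-c(k-j)})$. Its boundary contains $I'$. Therefore $I'$ is short, and

$$\varepsilon:=\sum_i|a_i-b|+d\,|I'|\lesssim\sum_{l\ge0}e^{-cl}\nu_{j+l}.$$

*The argument of $P$.* On $\partial\mathbf D\setminus I'$ the field is tangent to the circle and points away from $1$, where $P$ has a simple pole. Consider

$$P_0(u)=-ie^{i\vartheta/2}\,\frac{1-u/b}{1-u},\qquad Q_a(u)=\frac{(u-a)(1-\bar au)}{(u-b)(1-\bar bu)} .$$

The function $P_0$ has positive real part in $\mathbf D$, and has the same argument as $P$ on $\partial\mathbf D\setminus I'$. Each $Q_a$ is positive on $\partial\mathbf D\setminus\{b\}$. So

$$v=\arg\frac{P}{P_0\prod_i Q_{a_i}}$$

is harmonic in $\mathbf D$, and has a branch vanishing on $\partial\mathbf D\setminus I'$. It is bounded, since $\partial W$ is piecewise analytic. On $I'$ it is $O(d)$: the variation of $\arg X$ along $I$ is $O(d)$, and the two corners and the $O(d)$ factors each contribute a bounded jump.

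Let $\Gamma$ be a radius of $\mathbf D$ which is free of zeros and makes an angle at least $1/2$ with $b$. Let $\Theta$ be the branch of $\arg P$ on $\Gamma$ with $\Theta(0)=0$.

Along $\Gamma$, the argument of each $Q_a$ varies by at most $4\pi$. If $a$ is close to $b$, then $\log Q_a(u)-\log Q_a(0)=O(|a-b|\,|u|)$ on $\Gamma$. The Poisson formula gives $v(u)-v(0)=O(d|I'|\,|u|)$ there. Hence

$$\Theta(u)=\arg P_0(u)-\arg P_0(0)+O(\varepsilon),\tag{$**$}$$

and the error is $O(\varepsilon|u|)$ when $\varepsilon$ is small.

*A radius which $\gamma$ must cross.* The $H^2$ norm of $\log\bigl(h(u)/uh'(0)\bigr)$ is bounded by a universal constant [7]. By the Hardy–Littlewood maximal theorem, every arc of directions of length $1$ contains a positive measure set of radii along which $\arg(h(u)/u)$ has oscillation $O(1)$. Take $\Gamma$ to be such a radius. Then $h(\Gamma)$ has a lift

$$\Gamma^*\subset\tilde W\cap\{j-L-C\le\operatorname{Re}\le j-L\}.$$

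We claim that $\gamma$ meets $\Gamma^*$. Otherwise $\Gamma^*\subset J_j\cap J_N$. Its end point lies on $(\gamma[t_j,t_N]\cup I)+m$ for some integer $m$. For $m<0$ this set is disjoint from $\overline{J_N}$, except possibly for one point of $\gamma[t_j,t_N]$. For $m\ge0$, Step 1 shows that it is disjoint from $\overline{J_j}\cap\{\operatorname{Re}\le j-L\}$. This proves the claim.

Stop $\gamma$ when it first meets $\Gamma^*$, at a point corresponding to $u\in\Gamma$. Let $J$ be the domain enclosed between $\gamma$ and $\Gamma^*$, and let $Z$ be the number of zeros of $X$ in $J$.

In the coordinate $\omega=\frac1{2\pi i}\log u$, the curve $\Gamma^*$ is a vertical half-line. The curve $\gamma$ solves $\omega'=-iP$, is simple, and stays to the left of this half-line until it meets it. By the theorem of turning tangents, its total turning lies in $[0,\pi]$. The argument principle in $J$ gives

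$$\Theta(u)+2\pi Z\in[0,\pi].\tag{$***$}$$

By $(**)$, $Z\lesssim1+\varepsilon$.

If $m\ge0$ and $k+m\le j-3L$, then $D_k+m$ is connected, misses $\gamma$, and lies to the left of $\Gamma^*$ by Step 2. Its upper end is in $J$, so it is contained in $J$. For different $m$ these sets are disjoint. Hence $S_{j-3L}\le1+Z\lesssim1+\varepsilon$.

*The number $\varepsilon$ is not small.* Suppose it were. We have $P(0)>0$, $Q_a(0)=a/b$, $v(0)=O(\varepsilon)$ and $P_0(0)=e^{i(\vartheta-\pi)/2}$. It follows that $\vartheta=\pi+O(\varepsilon)$. Choose $\Gamma$ with direction in $[-2\pi/3,-\pi/3]$. Then $(**)$ gives

$$\Theta(u)=\arg\frac{1+u}{1-u}+O(\varepsilon|u|)\in(-\pi,0)\qquad(u\in\Gamma\setminus\{0\}),$$

which contradicts $(***)$. So $\varepsilon$ is bounded below, and $(*)$ follows.

**Step 4. Conclusion.** The sequence $\nu_i$ is non-decreasing, so $\nu_i\le S_{i+p}/p$ for every integer $p\ge1$. By $(*)$,

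$$S_k\le\frac Cp\sum_{l\ge0}e^{-cl}S_{k+3L+p+l}\qquad(L\le k\le N-4L).$$

Put $\delta=1/(3L+p)$. Let $k\ge L$ maximise $e^{-\delta k}S_k$; it exists because $S_k\le1+Cdk$. If $k\le N-4L$, the last inequality gives $1\le(C/p)\,e\sum_le^{-(c-\delta)l}$. This is false when $p$ is a large constant.

So $k>N-4L$. Comparing with the value at $L$ gives $e^{\delta(k-L)}\le1+Cdk$. Hence $k=O(L\log d)$, and $N=O(\log^2d)$. ◇

### 2.5 Passage from one level to the next.

Fix $n$, and put

$$U=G_{n+1}^{(n)}-\mathrm{id},\qquad \mu(y)=\sup_{\operatorname{Im}w\ge y}|U(w)|,\qquad d_n=\log(1/M_{n+1}).$$

By Proposition 2.3.1(c), $U=\alpha_n+o(1)$. For $\xi\in\mathbf R$ let $\Sigma_\xi=\{|\operatorname{Re}w-\xi|<R_n,\ \operatorname{Im}w>-R_n\}$.

**Lemma 2.5.1.** *For each $\xi$ there are a univalent map $\phi$ on $\Sigma_\xi$ and a $1$-periodic holomorphic function $X$ on $\{\operatorname{Im}>-2R_n\}$, with $|X|\le2$ and $X(i\infty)=\alpha_n$, such that on $\Sigma_\xi$*

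$$\phi=\mathrm{id}+o(1),\qquad\phi'=1+o(1),\qquad X\circ\phi=U\cdot(1+o(1)).$$

*For $y\ge-R_n+2$ we have $\mu(y+1)\le2\mu_X(y)$ and $\mu_X(y)\le2\mu(y-1)$.*

**Proof:** Write $G=G_n^{(n)}$. Take the strip between the half-line $\{\xi+it:t>-\rho_n/5\}$ and its image under $G$, and glue its sides by $G$. Linear interpolation shows that the result is quasiconformally a half-infinite cylinder, so it is conformally a punctured disk. Lifting its uniformisation gives a map $\phi$ with $\phi\circ G=\phi+1$.

Since $G(w)=w+1+O(\tau^{-2})$, each point of the cone $\{|\operatorname{Re}w-\xi|<\operatorname{Im}w+\rho_n/8\}$ reaches the strip in $O(\tau)$ steps, forwards or backwards, with vertical drift $o(1)$. So $\phi$ extends univalently to this cone.

Lemma 2.3.2 gives $\phi'=1+O(\tau^{-2})$ on $\{|\operatorname{Re}w-\xi|<3R_n,\ \operatorname{Im}w>-3R_n\}$. After adding a constant, $\phi=\mathrm{id}+o(1)$ there.

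Put $X=\phi\,G_{n+1}^{(n)}\phi^{-1}-\mathrm{id}$. It is $1$-periodic because $G_n$ and $G_{n+1}$ commute, so it extends to the half-plane. We have $X(\phi w)=\phi(w+U(w))-\phi(w)=U(w)(1+o(1))$.

Similarly, each $H\in\mathcal H_n$ commutes with $G_{n+1}$, so $U\circ H^{(n)}=U\cdot(1+o(1))$. The maps $H^{(n)}$ preserve heights up to $o(1)$, and one of them brings any given point within horizontal distance $3$ of $\xi$. This gives the comparison between $\mu$ and $\mu_X$. ◇

**Lemma 2.5.2.** *We have*

$$M_{n+1}\lesssim M_n\,(\alpha_n+e^{-R_n}).\tag{10}$$

*Moreover, each $X$ above satisfies $\mu_X(y)\le e^{d_n}\mu_X(y+1)$ for $y\ge-R_n/2$.*

**Proof:** Let $z=\sigma_{r_1}(x)$. By Lemma 2.2.2 and Proposition 2.3.1(b), the derivative of $\Phi_n\psi$ on the segment $[z,g_{n+1}z]$ is $1/m_n(x)$, up to a relative error $1/50$. Hence

$$|g_{n+1}z-z|\le2m_n(x)\,|U(\Phi_n\psi z)|\le2M_n\,\mu(-2r_1).$$

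By reflection the same bound holds on the mirror image of $\sigma_{r_1}$. The maximum principle between the two curves gives

$$M_{n+1}\le2M_n\,\mu(-2r_1)\le4M_n\,\mu_X(-2r_1-1).$$

By Schwarz's lemma, $|X-\alpha_n|\le3e^{-2\pi(y+R_n)}$ at height $y\ge-R_n$. This proves (10).

The displayed inequality also gives $\mu_X(-R_n/2)\ge M_{n+1}$, while $\mu_X(-R_n)\le2$. Since $\log\mu_X$ is convex and non-increasing, its slope beyond $-R_n/2$ is at least $-d_n$. ◇

For $t\ge0$ put $Y_{k,n}(t)=\min_x\operatorname{Im}\Psi_{k,n}(x+it)$. This function is continuous and unbounded. It is non-decreasing, by the minimum principle. We call the level $n$ *regular* if $\log d_n\le R_n^{1/5}$.

**Proposition 2.5.3.** *If $n$ is regular, then for $x\in\mathbf R$ and $t\ge0$,*

$$\Psi_{n,n+1}(x+it)=\alpha_nx+i\max\{Y_{n,n+1}(t),\ \operatorname{Im}\Psi_{n,n+1}(x)\}+O(R_n^{1/2}).$$

**Proof:** Write $\Psi,Y,a,d$ for $\Psi_{n,n+1},Y_{n,n+1},\alpha_n,d_n$, and $w=x+it$. By Lemma 2.5.2, section 2.4 applies to the fields $X$ after a bounded vertical translation. Koebe's theorem and (8) give, for $t\ge0$,

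$$U(\Psi w)=\Psi(G_{n+1}^{(n+1)}w)-\Psi(w)=\Psi'(w)(1+o(1)),\qquad|\Psi'(w)|\lesssim a+1/t .\tag{11}$$

**The upper part.** For $H\in\mathcal H_n$ we have $\Psi H^{(n+1)}=H^{(n)}\Psi$. So $\Psi(w)-aw$ is invariant, up to $o(1)$, under the translations by $s(H)/\beta_{n+1}$. These leave no gap of length $2/a$. By (11), $\Psi(w)-aw$ therefore has oscillation $O(1)$ on the line $t=1/a$. It is periodic and has a purely imaginary limit $iy_0$ at $i\infty$. By the maximum principle,

$$\Psi(w)=aw+iy_0+O(1)\qquad(t\ge1/a).\tag{12}$$

By (11), $|U|\lesssim a$ above the image of this line. So $\mu_X(y_0+C)\lesssim a$, and Schwarz's lemma gives

$$|X(\zeta)-a|\lesssim a\,e^{-2\pi(\operatorname{Im}\zeta-y_0)}\qquad(\operatorname{Im}\zeta\ge y_0+C).\tag{13}$$

**The real part.** Let $\Delta=C_1\log^2d$, where $C_1$ is a large constant. By regularity, $\Delta=o(R_n^{1/2})$. Let $t_0\ge0$ be minimal such that $|\operatorname{Re}\Psi-ax|\le2\Delta$ on $\{t\ge t_0\}$. By (12), $t_0\le1/a$. We show that the bound improves to $\Delta$ on $\{t\ge t_0\}$. By continuity and periodicity, this forces $t_0=0$.

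Let $w_0=x_0+it_1$ with $t_0\le t_1\le1/a$. Take $\phi$ and $X$ for $\xi=ax_0$, and put $T=C_2/a$, where $C_2$ is a large constant. The rectangle $\{|x-x_0|\le T,\ t_0\le t\le3T\}$ is mapped by $\Psi$ into $\Sigma_\xi$. On it, $X\circ\phi\Psi=(\phi\Psi)'(1+o(1))$.

Let $\gamma$ solve $\gamma'=iX(\gamma)$ with $\gamma(0)=\phi\Psi(w_0)$. For $0\le s\le T$ we then have $\gamma(s)=\phi\Psi(w(s))$, where $w'=i(1+o(1))$. The point $w(s)$ stays in the rectangle, and $\operatorname{Im}w(s)\ge s/2$. By (11), $|X(\gamma(s))|\lesssim C_2/s$.

By (12), $\operatorname{Re}\gamma(T)=ax_0+O(C_2)$ and $\operatorname{Im}\gamma(T)\ge y_0+C_2/2-O(1)$. If $C_2$ is large, (13) shows that $\gamma$ continues to $i\infty$ with $|X|\le2a$, and that $\operatorname{Re}\gamma$ varies by $O(1)$ after time $T$.

Proposition 2.4.2 now gives $|\operatorname{Re}\Psi(w_0)-ax_0|\le C\log^2d$, with $C$ independent of $C_1$. This is the required improvement.

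**The imaginary part.** Let $0<t\le1/a$, and choose a point of height $t$ at which $Y(t)$ is attained. By the estimate just proved, $\Psi$ maps the vertical half-line above this point into some $\Sigma_\xi$. On the image of the half-line under $\phi\Psi$ we have $|X|\lesssim1/t$.

Lemmas 2.4.1 and 2.5.1 give $\mu(Y(t)+L+2)\lesssim1/t$. By (11), $|\Psi'|\lesssim1/t$ at every point of the closed upper half-plane whose image has height at least $Y(t)+L+2$. So for every $x$ the function

$$s\longmapsto\max\{\operatorname{Im}\Psi(x+is),\ Y(t)+L+2\}$$

varies by $O(1)$ on $[0,t]$. Since $\operatorname{Im}\Psi(x+it)\ge Y(t)$, we obtain

$$\operatorname{Im}\Psi(x+it)=\max\{Y(t),\operatorname{Im}\Psi(x)\}+O(L).$$

This is trivial for $t=0$. It also holds for $t>1/a$. Indeed (12) gives $\operatorname{Im}\Psi(x+it)=Y(t)+O(1)$, and the case $t=1/a$ gives $\operatorname{Im}\Psi(x)\le Y(t)+O(L)$. ◇

### 2.6 The arithmetic condition.

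**Proposition 2.6.1.** *If $\alpha$ satisfies (T), then all large $n$ are regular.*

**Proof:** Put $x_n=\log(1/M_n)$ and $y_n=\log(1/\beta_n)$, so that $x_n\le y_n$. By (10), for some constant $C_0$, the numbers $u_n=x_n+C_0n$ satisfy

$$u_{n+1}\ge u_n+\min\{y_{n+1}-y_n,\ e^{x_n/10}\}.$$

By Lemma 2.2.1, $x_n\gtrsim n$. Fix $0<c<1$ with $cu_n\le x_n/50$ for large $n$, and let $\mathcal E(u)=e^{cu}$. For every large $n$,

$$u_{n+1}\ge u_n+y_{n+1}-y_n\qquad\text{or}\qquad u_{n+1}\ge\mathcal E(u_n).$$

If $n$ is not regular, then $x_{n+1}=d_n>\exp(e^{x_n/50})$, so $u_{n+1}\ge\mathcal E(\mathcal E(u_n))$.

Put $\lambda=(A+1)/c$. Condition (T) gives $y_{n+1}\le\log2+e^{Ay_n}$. Hence $\mathcal E(\lambda y_n)\ge\lambda y_{n+1}$ for large $n$. Also, for large $n$, we have $\mathcal E(u)\ge2u$ and $\mathcal E'(u)\ge\lambda$ when $u\ge u_n$.

Let $k_n\ge 0$ be the least integer such that $\mathcal E^{\circ k_n}(u_n)\ge\lambda y_n$. Since $u_n\le y_n/c<\lambda y_n$, we have $k_n\ge1$.

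In the first alternative, $\mathcal E^{\circ k_n}(u_{n+1})\ge\lambda y_n+\lambda(y_{n+1}-y_n)$. In the second, $\mathcal E^{\circ k_n}(u_{n+1})\ge\mathcal E(\lambda y_n)\ge\lambda y_{n+1}$. So in both cases $k_{n+1}\le k_n$. If $n$ is not regular, then

$$\mathcal E^{\circ(k_n-1)}(u_{n+1})\ge\mathcal E(\lambda y_n)\ge\lambda y_{n+1},$$

so $k_{n+1}<k_n$. This can happen only finitely many times. ◇

From now on we assume (T).

**Proposition 2.6.2.** *For all large $k$ and all $n\ge k$, there is a real function $y_{k,n}$ such that, for $x\in\mathbf R$ and $t\ge0$,*

$$\Psi_{k,n}(x+it)=\frac{\beta_n}{\beta_k}\,x+i\max\{Y_{k,n}(t),\,y_{k,n}(x)\}+O(R_k^{1/2}).\tag{14}$$

**Proof:** Fix $k$. We first prove the formula, by induction on $n$, with some non-decreasing function $Z_n$ in place of $Y_{k,n}$ and with an error at most $e_n$. For $n=k$ take $Z_k(t)=t$, $y_{k,k}=0$ and $e_k=0$.

By Proposition 2.5.3 and Lemma 2.3.3, $\Psi_{n,n+1}(x+it)$ is within $O(R_n^{1/2})$ of

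$$\alpha_nx+i\max\{Y_{n,n+1}(t),\ \operatorname{Im}\Psi_{n,n+1}(x),\ 0\}.$$

Apply $\Psi_{k,n}$, using (8) and the formula at level $n$. A non-decreasing function commutes with maxima. So the formula holds at level $n+1$, with $Z_{n+1}=Z_n\circ\max\{Y_{n,n+1},0\}$ and

$$e_{n+1}\le e_n+CR_n^{1/2}\Bigl(\frac{\beta_n}{\beta_k}+\frac1{R_n}\Bigr).$$

By Lemma 2.2.1, these increments have sum $\lesssim1+M_k^{-1}\sum_{n\ge k}M_n^{19/20}\lesssim R_k^{1/2}$.

Finally, minimising over $x$ gives $Y_{k,n}=\max\{Z_n,\inf y_{k,n}\}+O(R_k^{1/2})$. So $Z_n$ may be replaced by $Y_{k,n}$. ◇

## 3. Proof of the main theorem.

Write $\eta_n=\operatorname{Im}\Phi_n$. It is $1$-periodic, so it is a positive function on $K\setminus\{0\}$, and it tends to $\infty$ at $0$. Let $\pi_k=E\circ\Phi_k^{-1}$. This map is bounded on $\{\operatorname{Im}w>-R_k\}$, uniformly in $k$. By Cauchy's estimate,

$$|\pi_k'(w)|\lesssim1/R_k\qquad(\operatorname{Im}w\ge-R_k/2).\tag{15}$$

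Thus an error $O(R_k^{1/2})$ at level $k$ is an error $O(R_k^{-1/2})$ in the dynamical plane.

**Proposition 3.1.** *The functions $\beta_n\operatorname{Re}\Phi_n$ converge uniformly on $\tilde K$ to a continuous function $\theta$, which satisfies*

$$\theta(\zeta+1)=\theta(\zeta)+1,\qquad\theta\circ F=\theta+\alpha,\qquad\operatorname{Re}\Phi_k=\theta/\beta_k+O(R_k^{1/2}).$$

**Proof:** By (14), $|\beta_k\operatorname{Re}\Phi_k-\beta_n\operatorname{Re}\Phi_n|\lesssim\beta_kR_k^{1/2}$ on $\tilde K$, and this tends to $0$. The two identities follow from Proposition 2.3.1(a) and (c). ◇

We also write $\theta:K\setminus\{0\}\to\mathbf R/\mathbf Z$ for the induced map. For $z=E(\zeta)\in K$, let

$$\Lambda_n(z)=\{0\}\cup\pi_n\bigl(\Phi_n(\zeta)+i[0,\infty)\bigr),$$

and put $\Lambda_n(0)=\{0\}$. This is a continuum containing $0$ and $z$. It depends continuously on $z\in K$ in the Hausdorff metric.

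**Lemma 3.2.** *The sets $\Lambda_n(z)$ converge, uniformly in $z$, to a continuum $\Lambda(z)\subset K$. For $z,z'\in K\setminus\{0\}$ the following are equivalent:*

*(i) $z'\in\Lambda(z)$;*

*(ii) $\theta(z')=\theta(z)$, and $\eta_k(z')\ge\eta_k(z)-CR_k^{1/2}$ for some $C$ and all large $k$;*

*(iii) the same as (ii), with the inequality required only for infinitely many $k$.*

**Proof:** By (14), for $n\ge k$,

$$\Psi_{k,n}(\Phi_n(\zeta)+is)=\Phi_k(\zeta)+iu(s)+O(R_k^{1/2}),\tag{16}$$

where $u$ is a continuous non-decreasing map of $[0,\infty)$ onto itself. By (15), the Hausdorff distance between $\Lambda_n(z)$ and $\Lambda_k(z)$ is $O(R_k^{-1/2})$. This proves uniform convergence. The limit lies in $K$, because $\Lambda_n(z)\subset E(\mathcal N_n(r_1))\cup\{0\}$.

Assume (i), and write $z'$ as a limit of points $\pi_n(\Phi_n(\zeta)+is_n)$. The lifts $\Phi_n^{-1}(\Phi_n(\zeta)+is_n)$ are bounded, by (16) and because $z'\ne0$. A subsequence converges to a lift $\zeta'$ of $z'$. By (16), $\Phi_k(\zeta')$ is within $O(R_k^{1/2})$ of the vertical half-line above $\Phi_k(\zeta)$, for every large $k$. This gives (ii), which implies (iii).

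Assume (iii). By Proposition 3.1 and (15), $z'$ is within $O(R_k^{-1/2})$ of $\Lambda_k(z)$ for infinitely many $k$. This gives (i). ◇

We can now prove

**Proposition 3.3.** *There is a homeomorphism $\Xi$ from $K$ onto a star-shaped set $S$ for which (a) holds. The function $\ell$ is upper semicontinuous, and for every $\theta_0$,*

$$\limsup_{\theta\to\theta_0^+}\ell(\theta)=\limsup_{\theta\to\theta_0^-}\ell(\theta)=\ell(\theta_0).\tag{17}$$

**Proof:** Consider the relation $z'\in\Lambda(z)$ on a fibre of $\theta$. It is total by (iii) and transitive by (ii). It is also antisymmetric. Indeed, if it holds both ways, suitable lifts satisfy $|\Phi_k(\zeta)-\Phi_k(\zeta')|\lesssim R_k^{1/2}$ for all large $k$, and (15) gives $z=z'$.

So if $z\ne z'$ lie in the same fibre, one of $\Lambda(z),\Lambda(z')$ is strictly contained in the other.

Take a Whitney map, that is, a continuous function on the space of subcontinua of $K$ which vanishes on points and is strictly increasing under inclusion. Let $r(z)$ be its value on $\Lambda(z)$, and put

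$$\Xi(z)=r(z)e^{2\pi i\theta(z)},\qquad\Xi(0)=0 .$$

This map is continuous and injective on the compact set $K$. The image of $\Lambda(z)$ is a connected subset of a ray, and contains $0$ and $\Xi(z)$. So $S=\Xi(K)$ is compact and star-shaped. Part (a) follows from Proposition 3.1.

By Proposition 2.3.1(c) and (15), the maps $f^{\pm q_n}$ tend to the identity uniformly on $K$. They shift $\theta$ by $\beta_n$ in opposite directions. Applying them to the end point of a hair gives (17). ◇

Let $\ell_*$ be the lower semicontinuous envelope of $\ell$. By invariance of domain, $\Xi(\Omega)$ is the interior of $S$.

**Lemma 3.4.** *If $f$ is non-linearisable, then $\ell_*=0$ and $\Omega$ is empty. Otherwise $\ell_*>0$, and $\Omega=\Xi^{-1}\{r<\ell_*(\theta)\}$ is a linearisation domain.*

**Proof:** Suppose $\ell_*(\theta_0)>0$. Then $S$ contains a circular arc centred at $0$. By (a), finitely many images of this arc under the dynamics meet every ray, and their union is a compact set avoiding $0$. So $\ell$ is bounded below, and the interior of $S$ is the connected set $\{r<\ell_*(\theta)\}$.

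Then $\Omega$ is a bounded invariant domain containing $0$. It is simply connected because $K$ is full. By Schwarz's lemma it is a linearisation domain.

Conversely, if $f$ is linearisable, then $K$ contains small invariant curves around $0$. As $K$ is full, $0\in\Omega$. ◇

**Proposition 3.5.** *If $f$ is linearisable, then $\partial\Omega$ meets each hair exactly once. Hence it is a Jordan curve, and $\ell_*$ is continuous.*

**Proof:** Every hair starts in $\Omega$ and ends outside it, so it meets $\partial\Omega$. Put

$$a_n=\min_{\overline\Omega\setminus\{0\}}\eta_n,\qquad b_n=\max_{\partial\Omega}\eta_n .$$

Fix $k$, and choose $z_0\in\Omega\setminus\{0\}$ with $\eta_k(z_0)\le a_k+1$.

We claim that $\eta_n(z_0)>b_n$ for large $n$. The simply connected domains $\{0\}\cup\pi_n\{\operatorname{Im}w>-R_n\}$ contain $K$ and shrink to it. In each of them, the hyperbolic distance from $0$ is a decreasing function of $\eta_n$. For $z_0$ this distance is bounded by the distance in $\Omega$. The points of $\partial\Omega\subset\partial K$ become uniformly close to the boundaries of these domains, so for them it tends to infinity, by Koebe's theorem. This proves the claim.

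For such $n$, the definition of $Y_{k,n}$ gives

$$Y_{k,n}(b_n)\le Y_{k,n}(\eta_n(z_0))\le\eta_k(z_0)\le a_k+1 .$$

The set $\Phi_n(E^{-1}\overline\Omega)$ contains a point of height $a_n$, and is invariant under the maps $H^{(n)}$. So it comes within distance $3$ of every point of that height. By (8), $Y_{k,n}(a_n)\ge a_k-O(1)$. Thus

$$Y_{k,n}(b_n)-Y_{k,n}(a_n)=O(1).$$

Now let $z,z'\in\partial\Omega$ lie on the same hair, and take lifts with the same value of $\theta$. At level $n$ their heights lie in $[a_n,b_n]$, and their real parts differ by $O(R_n^{1/2})$. By (8), removing this horizontal difference changes $\Psi_{k,n}$ by an amount which tends to $0$ as $n\to\infty$. Then (14) gives

$$|\eta_k(z)-\eta_k(z')|\le Y_{k,n}(b_n)-Y_{k,n}(a_n)+O(R_k^{1/2})=O(R_k^{1/2}).$$

This holds for all large $k$, so $z=z'$ by Proposition 3.1 and (15).

Hence $\theta$ is a continuous bijection from the compact set $\partial\Omega$ onto the circle. So $\partial\Omega$ is a Jordan curve, and $\Xi(\partial\Omega)$ is the graph of the continuous function $\ell_*$. ◇

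This proves (c). There remain (b) and (d).

**Proposition 3.6.** *Statements (b) and (d) hold.*

**Proof:** In both cases $\ell_*$ is continuous. A non-empty open subset of $K\setminus\overline\Omega$ contains a point with polar coordinates $(r,\theta_0)$ in $S$ satisfying $\ell_*(\theta_0)<r<\ell(\theta_0)$.

There are angles $\theta_1$ arbitrarily close to $\theta_0$ with $\ell(\theta_1)<r$. Among the angles between $\theta_0$ and $\theta_1$ at which $\ell\ge r$, let $\theta_2$ be the closest to $\theta_1$. By (17), $\ell(\theta_2)=r$. So end points accumulate at the given point.

Next choose $r'<r$ close to $r$, and a short open interval around $\theta_0$ on which $\ell_*<r'$. In this interval the set $\{\ell>r\}$ has no isolated point, by (17). Its closure lies in $\{\ell\ge r\}$, which contains no subinterval. So this closure contains a Cantor set, and the product of that set with $[r',r]$ is a comb. This proves (d).

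Finally, suppose that $f$ is non-linearisable. For each $r>0$ the closed set $\{\ell\ge r\}$ is totally disconnected. So a subcontinuum of $S$ which avoids $0$ lies on one ray. A subcontinuum containing $0$ is star-shaped, since each component of its part in $\{|z|\ge r\}$ lies on one ray and reaches $|z|=r$.

Hence $S$ is hereditarily unicoherent, and it is a smooth fan with branch point $0$. Its end points are dense by (d). By [3] and [4] it is the Lelek fan. ◇

This ends the proof of the main theorem.

**Proof of the Corollary:** Let $K$ be the union of the closure of the Siegel disk with its bounded complementary components. Since $f$ is univalent on a simply connected domain containing this closure, $K$ is a Siegel compactum. By (c), its interior is a Jordan linearisation domain containing the Siegel disk. By maximality, it is the Siegel disk. ◇

## 4. Remarks.

1. Condition (T) is used only in Proposition 2.6.1. So for every irrational $\alpha$, either $K$ satisfies the conclusions of the Main Theorem, or its external circle map satisfies $M_{n+1}<\exp(-\exp(M_n^{-1/50}))$ for infinitely many $n$.

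2. The function $\theta-\operatorname{Re}\zeta$ is bounded on $\tilde K$. Hence, under (T), the quantity $\operatorname{Re}(F^j(\zeta)-\zeta)-j\alpha$ is bounded uniformly for $\zeta\in\tilde K$ and $j\in\mathbf Z$. Orbits in the hedgehog wind around the fixed point at the rate $\alpha$, with bounded error.

3. No assumption is made on critical points or on a global extension of $f$. The theorem applies in particular to the hedgehogs of every rational or transcendental map at a fixed point whose rotation number satisfies (T).

4. We do not claim that (T) is the optimal condition. Nor do we claim that $\Xi$ extends to a homeomorphism of the plane, or that the hairs are smooth as they are in the comb of [1].

## References

[1] K. BISWAS, *Smooth combs inside hedgehogs*, Discrete Contin. Dyn. Syst. **12** (2005), 853–880.

[2] K. BISWAS, *Positive area and inaccessible fixed points for hedgehogs*, Ergodic Theory Dynam. Systems **36** (2016), 1839–1850.

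[3] W. D. BULA, L. G. OVERSTEEGEN, *A characterization of smooth Cantor bouquets*, Proc. Amer. Math. Soc. **108** (1990), 529–534.

[4] W. J. CHARATONIK, *The Lelek fan is unique*, Houston J. Math. **15** (1989), 27–34.

[5] D. CHERAGHI, *Topology of irrationally indifferent attractors*, arXiv:1706.02678.

[6] A. CHÉRITAT, *Relatively compact Siegel disks with non-locally connected boundaries*, Math. Ann. **349** (2011), 529–542.

[7] P. L. DUREN, Y. J. LEUNG, *Logarithmic coefficients of univalent functions*, J. Analyse Math. **36** (1979), 36–43.

[8] J. B. GARNETT, D. E. MARSHALL, *Harmonic Measure*, Cambridge University Press, 2005.

[9] W. R. LIM, *Lebesgue measure of the postcritical set of neutral quadratic polynomials*, arXiv:2609.35563.

[10] R. PÉREZ-MARCO, *Fixed points and circle maps*, Acta Math. **179** (1997), 243–294.

[11] R. PÉREZ-MARCO, *On quasi-invariant curves*, Astérisque **416** (2020); arXiv:1802.06726.

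[12] R. PÉREZ-MARCO, *Unique ergodicity of hedgehogs*, arXiv:2609.28797.

[13] G. ROTTENFUSSER, J. RÜCKERT, L. REMPE, D. SCHLEICHER, *Dynamic rays of bounded-type entire functions*, Ann. of Math. **173** (2011), 77–125.

[14] M. SHISHIKURA, F. YANG, *The high type quadratic Siegel disks are Jordan domains*, J. Eur. Math. Soc. (published online 2024).

[15] J.-C. YOCCOZ, *Conjugaison différentiable des difféomorphismes du cercle dont le nombre de rotation vérifie une condition diophantienne*, Ann. Sci. École Norm. Sup. **17** (1984), 333–359.

[16] J.-C. YOCCOZ, *Petits diviseurs en dimension 1*, Astérisque **231** (1995).

[17] J.-C. YOCCOZ, *Analytic linearization of circle diffeomorphisms*, in Dynamical Systems and Small Divisors, Lecture Notes in Math. **1784**, Springer, 2002, 125–173.
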